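\documentclass[a4paper,12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)},noitemsep}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{para}{9pt}{9pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
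\newcommand{\rH}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\MB}{M_{\mathrm{B}}}
\newcommand{\MD}{M_{\mathrm{Dol}}}
\newcommand{\MH}{M_{\mathrm{Hod}}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}

\title{The $P=W$ conjecture for disconnected reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $P=W$ conjecture for the intersection cohomology of character varieties of closed curves of genus at least two, for all complex reductive groups, connected or not. This includes full orthogonal groups and character varieties twisted by outer automorphisms. We also prove the curious hard Lefschetz theorem for these varieties.
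\end{abstract}

\section{Introduction}

\begin{para}
For a smooth projective complex curve $C$ and a reductive group $G$, non-abelian Hodge theory gives a homeomorphism between the moduli space $\MD$ of $G$-Higgs bundles and the character variety $\MB$. The \emph{$P=W$ conjecture} of de Cataldo, Hausel, and Migliorini \cite{dchm} predicts that it matches the perverse filtration of the Hitchin map with the weight filtration. For singular moduli spaces, the question is posed in intersection cohomology; see de Cataldo and Maulik \cite[Question~4.1.7]{dcm} and Felisetti and Mauri \cite{fm}.

For $\GL_k$ in coprime degree, the conjecture was proved by Maulik and Shen \cite{ms} and by Hausel, Mellit, Minets, and Schiffmann \cite{hmms}. The coprime $\SL_k$ case was completed in a preprint of OpenAI \cite{oai}. Su \cite{su} treats connected reductive groups on punctured curves with generic local monodromy. The intersection cohomology version for connected groups is the subject of a preprint of Fu \cite{fu}, which we know only from its citation in \cite{hs}. We claim no new result for connected groups.

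Disconnected groups appear as soon as one takes fixed loci of finite symmetries of these moduli spaces, as in Barajas, Basu, and Garc\'ia-Prada \cite{bbg}. They also give the twisted character varieties of Boalch and Yamakawa \cite{by} and Shu \cite{shu}. The results above do not apply to them. A typical component of the moduli space is finite over a fixed locus in a moduli space for the identity component of $G$ on a cover of $C$, and the cohomology of a fixed locus need not be a summand of that of the ambient space.

Here we remove the connectedness assumption.
\end{para}

\begin{para}
We show in Theorem~\ref{thm-main} that if $C$ has genus at least $2$, then for every complex reductive group $G$, and on every component of the moduli space,
\[
P_k\,\IH^\bullet(\MD)=W_{2k}\,\IH^\bullet(\MB)=W_{2k+1}\,\IH^\bullet(\MB)\ .
\]
There is no coprimality or genericity hypothesis, and no earlier case of the conjecture is used.

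This follows from two results. Theorem~\ref{thm-chl} says that the class $\delta$ of a determinant line bundle satisfies hard Lefschetz for $W$, as it does for $P$. Theorem~\ref{thm-f} gives an operator $f$ which lowers both filtrations and satisfies $[[f,\delta],\delta]=4\delta$. Both filtrations are then split by the eigenspaces of $[f,\delta]$.
\end{para}

\begin{para}
This strategy is due to \cite{oai}, which builds on \cite{hmms}, and it is also used in \cite{su}. The construction of $f$ from a moving pole and eigenvalue monodromy, the arguments bounding its effect on $P$ and $W$, and the final step of linear algebra all appear in \cite{oai} for $\SL_k$. Our proof of Theorem~\ref{thm-chl} adapts the cell decomposition of Mellit \cite{mellit}.

Three further steps are needed in our setting. We build the auxiliary moduli spaces as fixed loci, using a theorem of Bu \cite{bu}. We construct cells in the presence of outer automorphisms, and control the symplectic form on them using $K_2$. Finally, strictly semistable objects could contribute an error term to the double commutator, and we show in Lemma~\ref{lem-error} that it vanishes.

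We do not treat punctured or orbifold curves.
\end{para}

\section{Higgs bundles and local systems}

We begin by fixing the moduli spaces and their filtrations. Cohomology has rational coefficients, and functors between sheaves are derived. We use the decomposition and relative hard Lefschetz theorems \cite{bbd}, and mixed Hodge modules \cite{saito}. For a variety $M$, we write $\cI_M$ for its intersection complex, shifted to agree with $\bQ$ on the smooth locus.

\begin{para}[Bundles]\label{para-bundles}
Let $C$ be a connected smooth projective complex curve of genus $g\geq2$, with fundamental group $\pi$. Let $G$ be a complex reductive group with identity component $G^\circ$, and put $\Gamma=G/G^\circ$. Fix a homomorphism $\varphi\colon\pi\to\Gamma$, with associated $\Gamma$-cover $C'\to C$. By a \emph{bundle}, we mean a $G$-bundle $E$ on $C$ with an isomorphism $E/G^\circ\simeq C'$. In particular, $E\to C'$ is a $G^\circ$-bundle.

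Replacing $G$ by the preimage of $\varphi(\pi)$ does not change this notion. We therefore assume that $\varphi$ is surjective, so that $C'$ is connected.

We also fix a faithful representation of the form $V=V_0\oplus V_0^\vee$, so that $G\subset\SL(V)$. Its trace form is denoted by $(-,-)$, and is positive definite on cocharacters.
\end{para}

\begin{para}[Moduli spaces]\label{para-nah}
Let $\Hom_\varphi(\pi,G)$ be the variety of lifts of $\varphi$, and put
\[
\MB=\Hom_\varphi(\pi,G)\git G^\circ\ .
\]
The full character variety $\Hom(\pi,G)\git G$ is a disjoint union of finite quotients of such spaces.

Let $\MH\to\bA^1$ be the moduli space of bundles with an $\hbar$-connection, such that the corresponding $G^\circ$-object on $C'$ is semistable of torsion degree. Its fibre at $\hbar=0$ is $\MD$, and its fibre at $\hbar=1$ is analytically isomorphic to $\MB$. Harmonic metrics give a homeomorphism
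\begin{equation}\label{eq-nah}
\MD\times\bA^1\simeq\MH
\end{equation}
over $\bA^1$, which preserves automorphism groups of polystable objects. At $\hbar=1$, it is the non-abelian Hodge correspondence. See Simpson \cite[II, \S9]{simpson} and \cite[\S4]{simpson-hodge}. Connectedness plays no role here, since framed $G$-objects form the closed locus of framed $\GL(V)$-objects whose monodromy group lies in $G$.
\end{para}

\begin{para}[The filtrations]
Put $n=\dim\MB$. The characteristic polynomial in $V$ defines a proper map $h\colon\MD\to A$ to an affine space, and
\[
P_k\,\IH^\bullet(\MD)=\operatorname{im}\bigl(\rH^\bullet(A,{}^{\mathrm p}\tau_{\leq k+n/2}\,h_*\cI_{\MD})\longrightarrow\IH^\bullet(\MD)\bigr)\ .
\]
Any proper map to an affine variety gives the same filtration, since it is the affinization followed by a finite map. We write $W$ and $F$ for weight and Hodge filtrations, and identify $\IH^\bullet(\MD)$ with $\IH^\bullet(\MB)$ using \eqref{eq-nah}.
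\end{para}

\begin{example}\label{eg}
For $G=\mathrm{O}_k$, we obtain orthogonal bundles with a fixed non-trivial determinant. For $G=\GL_k\rtimes\bZ/2$, with the action by inverse transpose, we obtain Hermitian bundles on an \'etale double cover.

Central twists are also included. Let $G_0$ be connected and let $\zeta\in G_0$ be central of order $k$. Let $H$ be the Heisenberg group of order $k^3$, with generators $a,b$, and put $G=(G_0\times H)/\langle(\zeta,[a,b])\rangle$. Let $\varphi$ send the first two standard generators of $\pi$ to the classes of $a,b$, and the others to $1$. Then
\[
\MB=\Bigl\{(A_i,B_i)\in G_0^{2g}\Bigm|\prod\nolimits_i[A_i,B_i]=\zeta\Bigr\}\git G_0\ .
\]

Finally, let a finite group $\Phi$ act on $G_0$, possibly trivially. The fixed stack $(\mathrm{B}G_0)^\Phi$ is a finite disjoint union of classifying stacks of reductive groups, which are often disconnected. So the $\Phi$-fixed loci in the stacks of $G_0$-Higgs bundles and $G_0$-local systems are the corresponding stacks for these groups.
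\end{example}

Call a representation \emph{irreducible} if its image normalizes no proper parabolic subgroup of $G^\circ$. Such a representation has a closed orbit, and its centralizer is finite modulo the centre $\mathrm Z(G)$. The corresponding points of the moduli spaces are called \emph{stable}.

\begin{lemma}\label{lem-dim}
Put $z=\dim\mathrm Z(G)$. Then $\Hom_\varphi(\pi,G)$ has pure dimension $(2g-1)\dim G+z$, and irreducible representations are dense in it. Hence every fibre of $\MH\to\bA^1$ has pure dimension $n=(2g-2)\dim G+2z$, with dense stable locus.
\end{lemma}

\begin{proof}
The relator of $\pi$ takes values in $[G,G]$, which has dimension $\dim G-z$. So every component has at least the stated dimension. The tangent space at an irreducible representation has exactly this dimension. It remains to show that the reducible locus has smaller dimension, which we do by induction on $\dim G$.

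A reducible representation lies in $\mathrm N_G(P)=L\ltimes U_P$, where $P$ is maximal among the proper parabolic subgroups of $G^\circ$ whose normalizer surjects onto $\Gamma$. Then $\dim\mathrm Z(L)=z+1$. Put $u=\dim U_P\geq1$. Filtering $U_P$ by its central series shows that a fibre of $\Hom_\varphi(\pi,\mathrm N_G(P))\to\Hom_\varphi(\pi,L)$ has dimension at most
\[
\dim\mathrm Z^1(\pi,\fu_P)=(2g-1)u+\dim\rH^2(\pi,\fu_P)\ .
\]
The last term is at most $u$. It vanishes on a dense open subset of the base, since it is killed by twisting with a general character of $\pi$ through a central cocharacter of $L$ with positive weights on $\fu_P$. Conjugation adds at most $u$ dimensions. So the reducible locus of type $P$ has dimension at most
\[
(2g-1)\dim L+z+(2g+1)u<(2g-1)(\dim L+2u)+z\ ,
\]
as required. The last statement follows using \eqref{eq-nah}.
\end{proof}

\section{A moving pole}\label{sec-pole}

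We now realize $\IH^\bullet(\MD)$ as a summand in the cohomology of an orbifold, by allowing a pole with a flag. In \S\S\ref{sec-pole}--\ref{sec-f}, we assume that $\mathrm Z(G)$ is finite.

\begin{para}[Notation]
Fix a maximal torus and a Borel subgroup $T\subset B=TU\subset G^\circ$. Put $r=\dim T$ and $b=\dim U$, and let $\Lambda\subset\ft$ be the cocharacter lattice. For a proper parabolic subgroup $P\supset T$ of $G^\circ$, let $\gamma_P$ be the sum of the roots in $\fu_P$, and $\gamma_P^\vee$ the sum of their coroots. Let $\Xi$ be the finite set consisting of all roots and all $\gamma_P$.
\end{para}

\begin{para}[Logarithmic connections]\label{para-log}
Let $\cN$ be the stack of tuples $(x,\hbar,E,\nabla)$, where $x\in C'$ has image $\bar x\in C$, $E$ is a bundle, and $\nabla$ is an $\hbar$-connection with a logarithmic pole at $\bar x$, such that the $G^\circ$-object on $C'$ is semistable. Its degree is $\Gamma$-invariant, hence torsion. The point $x$ reduces $E$ to $G^\circ$ near $\bar x$.

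Let $\cN'$ be the stack of semistable $G^\circ$-objects of torsion degree on $C'$, with logarithmic poles over $\bar x$. By Fernandez Herrero and Zhang \cite{fhz}, it has affine diagonal and a good moduli space which is quasi-projective over $C'\times\bA^1$. By their semistable reduction theorem, the $\Gm$-action scaling $(\hbar,\nabla)$ has limits at $0$ on this space. At $\hbar=0$, the Hitchin map is proper; see also Faltings \cite{faltings}.

The group $\Gamma$ acts on $C'$, and acts on $\mathrm BG^\circ$ with quotient $\mathrm BG$. By descent, $\cN$ is the fixed stack $(\cN')^\Gamma$; compare \cite{bggm}. We now apply Bu \cite[Theorem~3.1]{bu}: if a stack is locally of finite type with affine diagonal over a noetherian base of characteristic zero, and has a separated good moduli space, then the fixed stack of a finite group action over the base has a good moduli space which is finite over the original one.

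It follows that $\cN$ has a quasi-projective good moduli space $N$, on which limits at $0$ exist, and that the Hitchin map $h\colon N|_{\hbar=0}\to A'$ is proper. Here $A'\supset A\times C'$ is the vector bundle over $C'$ of characteristic polynomials with poles at $\bar x$. The locus of zero residue is a closed subspace $\MH\times C'\subset N$.
\end{para}

\begin{para}[The determinant class]\label{para-delta}
Consider the line bundle $\det\mathrm R\Gamma(C,E(V))$ on $\cN$. A cocharacter of an automorphism group splits $E(V)$ into weight spaces $E_j$ of degree $0$, so it acts on this line with weight $(1-g)\sum_jj\operatorname{rk}E_j=0$. By Alper \cite[Theorem~10.3]{alper}, a power of the line bundle descends to $N$. We obtain a class $\delta\in\rH^2(N)$, whose restriction to $\MH\times C'$ comes from $\MH$. On $\cN$, Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq-delta}
\delta=\int_C\ch_2(E(V))\ .
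\end{equation}

On $\MD$, the class $-\delta$ is $h$-ample. For $\SL(V)$, this is the usual polarization \cite{faltings,simpson}. In general, the map from $\MD$ to the moduli space for $\SL(V)$ is proper, and it is affine because $\SL(V)/G$ is affine. So it is finite.
\end{para}

\begin{para}[Flags]
Let $\widetilde\cN\to\cN$ be the projective morphism parametrizing \emph{flags}, that is, Borel subalgebras of $\ad(E)_x$ containing the residue. The residue modulo the nilradical gives a map $t\colon\widetilde\cN\to\ft$.

Choose a regular dominant character $\chi$ of $T$ with $\langle\chi,\gamma_P^\vee\rangle\neq0$ for all $P$. It defines a relatively ample line bundle on $\widetilde\cN$. Let $\cY\subset\widetilde\cN$ be its semistable locus, in the sense of geometric invariant theory over $N$. This has a good moduli space $Y$, projective over $N$. We write $Y_{\hbar,t}$ for the fibres over $\bA^1\times\ft$, in which $x$ still varies.

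Suppose that an object with parameters $(\hbar,t)$ has a $\nabla$-invariant reduction to $\mathrm N_G(P)$, for a proper parabolic subgroup $P$. The residue theorem for the line bundle $\det\fu_P$ gives
\begin{equation}\label{eq-res}
\gamma(t)=-\hbar\deg(\det\fu_P)\quad\text{for some }\gamma\in\Xi\ .
\end{equation}
So if $\gamma(t)\notin\hbar\bZ$ for all $\gamma\in\Xi$, there is no such reduction, and every object with these parameters lies in $\cY$.
\end{para}

\begin{theorem}\label{thm-y}
The stack $\cY$ is Deligne--Mumford, and is smooth of relative dimension $n+2b$ over $C'\times\bA^1\times\ft$. The map $Y\to C'\times\bA^1\times\ft$ is a topological fibre bundle. In particular, restriction identifies $H=\rH^\bullet(Y)$ with each $\rH^\bullet(Y_{\hbar,t})$.
\end{theorem}

\begin{proof}
If a closed point of $\cY$ has infinite stabilizer, then the stabilizer has a non-trivial cocharacter. This reduces $(E,\nabla)$ to a Levi subgroup $L$ of some $\mathrm N_G(P)$, and $P$ is proper since $\mathrm Z(G)$ is finite. We may assume that $T\subset L$ and that the flag is $B$. Then $\gamma_P^\vee$ is central in $L$, so it acts on the point, with weight $\pm\langle\chi,\gamma_P^\vee\rangle\neq0$ on the line bundle. This contradicts semistability. So all stabilizers are finite.

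Relative deformations are governed by the complex $\ad_BE\to\ad_UE\otimes K_C(\bar x)$, where the subscripts denote sections with value at $x$ in the flag, or in its nilradical. This complex is Serre self-dual, with Euler characteristic $-n-2b$. Its $\rH^0$ vanishes, hence so does its $\rH^2$. This proves smoothness.

For the last part, we use a standard compactification; compare \cite{hrv}. Put $S=\bA^1\times\ft$, and write $\nu\colon Y\to S$ for the projection. Let $\Gm$ act on
\[
Z=\{(y,a,s)\in Y\times\bA^1\times S\mid\nu(y)=as\}
\]
by scaling $y$ and $a$. This variety is normal and quasi-projective. By \S\ref{para-log}, limits at $0$ exist, and the fixed locus is proper over $C'\times S$. Under these conditions, \cite[Theorem~11.2]{simpson-hodge} says that the points with no limit at $\infty$ form an open set with a geometric quotient $\bar Y$, proper over $C'\times S$.

By the smoothness just proved, $\bar Y$ is the coarse space of a Deligne--Mumford stack which is smooth over $C'\times S$, and $a=0$ is a relatively smooth divisor with complement $Y$. Lifting vector fields from the base to orbifold vector fields tangent to this divisor gives local trivializations.
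\end{proof}

\begin{lemma}\label{lem-summand}
Let $q\colon Y|_{t=0}\to N$ be the projection, and put $\cI=\cI_{\MH\times C'}$. There are morphisms
\[
\iota\colon\cI\longrightarrow q_*\bQ[2b]\ ,\qquad p\colon q_*\bQ[2b]\longrightarrow\cI\ ,\qquad p\iota=\mathrm{id}\ ,
\]
which at stable points identify $\bQ$ with $\rH^{2b}(G^\circ/B)$ by the orientation. On each fibre over $C'\times\bA^1$, both complexes are semisimple perverse sheaves shifted by $[-n]$, and morphisms between them are determined by their stalks at stable points.
\end{lemma}

\begin{proof}
Choose $t_0$ with $\gamma(t_0)\neq0$ for all $\gamma\in\Xi$, and restrict $Y$ to the line $t=st_0$. For $s\neq0$, no point of $\cN$ with this residue reduces to a proper Levi subgroup, because semistability would force $\deg(\det\fu_P)=0$, contradicting \eqref{eq-res}. Also, the residue is regular semisimple, so it lies in finitely many flags. Thus the proper map $Y|_{t\in\bC t_0}\to N\times\bA^1_s$ is finite over $s\neq0$.

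Nearby cycles preserve perversity and commute with proper pushforward. By Theorem~\ref{thm-y}, it follows that $q_*\bQ$ is perverse after shifting by the dimension of the source. It is semisimple by the decomposition theorem. The same argument applies on each fibre over $C'\times\bA^1$, where $\cI$ restricts to the intersection complex by \eqref{eq-nah}.

The fibre of $q$ over a stable point of $\MH\times C'$ is a finite quotient of $G^\circ/B$. So $\mathrm R^{2b}q_*\bQ$ is constant of rank one on the stable locus, which is dense by Lemma~\ref{lem-dim}. Summands with larger support do not contribute to this degree at general points of that locus. Hence the summands of $q_*\bQ[2b]$ whose support is a component of $\MH\times C'$ add up to $\cI$, and the lemma follows.
\end{proof}

\begin{para}[Local systems]\label{para-betti}
For fixed $x$, the stack of local systems on $C\setminus\{\bar x\}$ lifting $\varphi$ is $R/G^\circ$, where $R$ is a product of $2g$ components of $G$. Let $\partial\colon R\to G^\circ$ be the monodromy around $\bar x$. Adding an invariant flag gives the stack $\partial^{-1}(B)/B$, with a map $\mu$ to $B/U=T$. Let $X$ be the moduli space of its $\chi$-semistable locus, with fibres $X_y$ for $y\in T$. Put
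\[
\ft'=\{t\mid\gamma(t)\notin\bZ\setminus\{0\}\text{ for all }\gamma\in\Xi\}\ ,\qquad
T^\circ=\{y\mid\gamma(y)\neq1\text{ for all }\gamma\in\Xi\}\ ,
\]
and $e(t)=\exp(-2\pi\mathrm it)$. The open set $\ft'$ is connected, and contains $0$ and $e^{-1}(T^\circ)$.

For $\hbar=1$ and $t\in\ft'$, every connection is semistable by \eqref{eq-res}, and its residue is non-resonant. So the Riemann--Hilbert correspondence is an isomorphism of analytic stacks, in families over $C'\times\ft'$. It preserves invariant parabolic reductions and their position relative to the flag, hence also $\chi$-semistability.

Thus $Y_{1,t}\to C'$ is identified with a \emph{flat bundle} with fibre $X_{e(t)}$, that is, a bundle whose transition functions are locally constant algebraic automorphisms. Similarly, the locus of nilpotent residue in $N|_{\hbar=1}$ becomes a flat bundle of affine varieties, containing the trivial bundle $\MB\times C'$.
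\end{para}

\begin{para}[Weights]\label{para-weights}
Following Shende \cite{shende} and \cite{oai}, we give the base $C'$ of these flat bundles weight zero. Triangulate $C'$, embed it in the simplex on its vertices, and let $\Sigma$ be the union of the complex affine spans of its faces. Then $C'\subset\Sigma$ is a homotopy equivalence, and $\rH^\bullet(\Sigma)$ has type $(0,0)$. For any face, the union of the spans of the faces containing it is contractible, and every point has a Zariski neighbourhood inside such a union. So our flat bundles extend to Zariski locally trivial bundles over $\Sigma$.

Write $\mu\colon X_\Sigma\to T$ for the resulting morphism of varieties. We give $H$ the mixed Hodge structure defined by
\[
H\simeq\rH^\bullet(Y_{1,0})\simeq\rH^\bullet(X_{\Sigma,1})\ .
\]
We will use two facts, both of which also hold with $x$ fixed.
\begin{enumerate}
\item For $t\in\ft'$, the identification $H\simeq\rH^\bullet(X_{\Sigma,e(t)})$ preserves $W$.
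\item The morphisms $\iota$ and $p$ extend over $\Sigma$, and are Hodge classes of types $(b,b)$ and $(-b,-b)$.
\end{enumerate}
For (i), Theorem~\ref{thm-y} shows that $\mu$ is a fibre bundle over $e(\ft')$. So the sheaves $\mathrm R^j\mu_*\bQ$ are admissible variations of mixed Hodge structure on a Zariski open set containing $e(\ft')$, and their weight filtrations are flat.

For (ii), Lemma~\ref{lem-summand} shows that $\iota$ and $p$ are determined on each fibre by their normalization. So they are invariant under the transition functions, and they glue over $\Sigma$ since negative Ext groups vanish. The Hom spaces containing them embed, as mixed Hodge structures, in sums of copies of $\rH^{2b}(G^\circ/B)$ and of its dual.
\end{para}

\section{Curious hard Lefschetz}

Our goal here is the Lefschetz property for the weight filtration. Say that a cohomology group with an action of $\delta$ is \emph{Lefschetz with centre $m$} if it has only even weights, and $\delta^k\colon\Gr^W_{m-2k}\to\Gr^W_{m+2k}$ is an isomorphism for all $k\geq0$. This makes sense since a class of degree $2$ lies in $W_4$.

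\begin{theorem}\label{thm-chl}
$\IH^\bullet(\MB)$ is Lefschetz with centre $n$.
\end{theorem}

\begin{proof}
Fix $x$, and put $m=n+2b$. The maps $\iota$ and $p$ commute with $\delta$, because $\delta$ comes from $N$. By \S\ref{para-weights}, it is enough to show that
\[
\rH^\bullet(X_y)=\rH^\bullet_T(Q)\ ,\qquad Q=\partial^{-1}(yU)\ ,
\]
is Lefschetz with centre $m$ for general $y\in T^\circ$. The variety $Q$ is smooth, and $T$ acts on it with finite stabilizers.

Let $Z\simeq T'\times\bA^a$ be one of the pieces given by Lemma~\ref{lem-cells}, and let $c$ be its codimension. Since $T$ scales the invertible functions on $Z$, it acts on $T'$ by translations. The stabilizers are finite. Otherwise, a subgroup $\Gm$ would act on a fibre $\bA^a$, and would have a fixed point as $\bA^a$ has Euler characteristic $1$. So $\rH_T^\bullet(Z)=\rH^\bullet(T'/T)$, where $T'/T$ is a torus of dimension $m-2c$.

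The form $\omega$ of Lemma~\ref{lem-form} has rank $m$ on $Q$, hence rank at least $m-2c$ on $Z$. So it descends to a non-degenerate invariant form on $T'/T$. Its class is a non-zero multiple of $\delta$, since $\rH^2(T'/T)\to\rH^2(Z)$ is injective. By hard Lefschetz for an exterior algebra, $\rH_T^\bullet(Z)(-c)$ is Lefschetz with centre $m$.

Now add the pieces one at a time. If $Z$ is closed in an open union of pieces $Q'$, the Gysin sequence
\[
\cdots\longrightarrow\rH_T^{j-2c}(Z)(-c)\longrightarrow\rH_T^j(Q')\longrightarrow\rH_T^j(Q'\setminus Z)\longrightarrow\cdots
\]
commutes with $\delta$, and stays exact on $\Gr^W$. The five lemma finishes the proof.
\end{proof}

\begin{lemma}\label{lem-cells}
For general $y$, the variety $Q$ has a finite filtration by $T$-invariant open subsets whose successive differences have the form $Z\simeq T'\times\bA^a$, where $T'$ is a torus of dimension $m+r-2\operatorname{codim}_QZ$.
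\end{lemma}

\begin{proof}
Obtain $C\setminus\{\bar x\}$ by gluing the sides of a $4g$-gon with its vertices removed, and transport the flag to all the corners. A point of $\partial^{-1}(B)$ is then a cyclic sequence of Borel subgroups $B_0=B,B_1,\dotsc,B_{4g}=B$ of $G^\circ$, together with $2g$ elements of prescribed components of $G$. Each of these elements must carry the two Borel subgroups on one side to those on the paired side.

Fix the relative positions along the sides. Those on paired sides must match under the prescribed diagram automorphisms, so they have equal lengths. Choosing reduced words refines the sequence to a closed gallery, of length $\ell$ say. As in Deodhar \cite{deodhar}, fix also the position relative to $B$ of every member of this gallery. This partitions $\partial^{-1}(B)$ into finitely many $T$-invariant pieces. They are cut out successively by preimages of Bruhat cells, so they can be ordered to give an open filtration.

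Consider a step of the gallery in the direction of a simple reflection $\sigma$, starting in position $v$. The possible next members form a copy of $\bA^1$. If $v\sigma>v$, all of them have position $v\sigma$. If $v\sigma<v$, one has position $v\sigma$, and the rest have position $v$. Suppose that $s$ steps keep the position. As the gallery is closed, $(\ell-s)/2$ steps increase it.

Given the gallery, the choices for the element pairing two sides of position $w$ form a torsor under $B\cap wBw^{-1}$, which is isomorphic to $T\times\bA^{b-\ell(w)}$ as a variety. Torsors under connected solvable groups are trivial on an affine variety with trivial Picard group. So all the bundles in this construction are trivial, and the piece is isomorphic to
\[
\Gm^{s+2gr}\times\bA^{2gb-s/2}\ .
\]

On this piece, $\mu$ is a translate of a homomorphism on the first factor. A general $y$ avoids the images of the pieces where it is not surjective. On the other pieces, each component of $\mu^{-1}(y)$ is $T'\times\bA^{2gb-s/2}$, with $\dim T'=s+(2g-1)r$. Since $\dim Q=2g(2b+r)-b-r$, its codimension is $c=(2g-1)b-s/2$. Finally, $m=(2g-2)r+(4g-2)b$, so $\dim T'=m+r-2c$.
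\end{proof}

\begin{lemma}\label{lem-form}
There is a closed algebraic $2$-form $\omega$ on $Q$, of rank $m$ everywhere, whose kernel contains the directions of the $T$-orbits, and whose class is a non-zero multiple of the pullback of $\delta$. On each piece $Z$ as above, it is pulled back from an invariant form on $T'$.
\end{lemma}

\begin{proof}
Since $y$ is regular, conjugation gives a $T$-equivariant isomorphism $U\times\partial^{-1}(y)\simeq Q$. We take $\omega$ to be the pullback of the Goldman form on $\partial^{-1}(y)$, which has the following description; see Jeffrey \cite{jeffrey} and Guruprasad, Huebschmann, Jeffrey, and Weinstein \cite{ghjw}.

Choose a $2$-chain $\beta$ in the bar complex of $\pi_1(C\setminus\{\bar x\})$ whose boundary is the loop around $\bar x$. Then $\omega$ is the value on $\beta$ of the group cocycle
\[
\varpi(g_1,g_2)=\operatorname{tr}_V(g_1^{-1}\,dg_1\wedge dg_2\,g_2^{-1})\ .
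\]
Up to scale, $\varpi$ is the $2$-form component of the Bott--Shulman representative of $\ch_2$. As the boundary monodromy is constant, $\omega$ is closed and represents a non-zero multiple of \eqref{eq-delta}. On tangent spaces, it is the cup product on the parabolic cohomology of the adjoint local system. These statements are pulled back from $\SL(V)$, so they hold for disconnected $G$. The parabolic cohomology is the tangent space of $\partial^{-1}(y)$ modulo $\ft$. The trace form is non-degenerate on $\mathfrak g$, so $\omega$ has rank $m$ by Poincar\'e duality.

For the last statement, we use the relation of this form to $K_2$, as in Fock and Goncharov \cite{fg}. Let $K$ be the function field of $Z$. Its generic point sends $\beta$ to a $2$-chain of the stable group $\SL(K)$ with boundary $[y]$. Since $\SL(\bC)$ is perfect, we can make this a cycle by adding a chain of constant matrices, on which $\varpi$ vanishes.

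The group $\rH_2(\SL(K),\bZ)=K_2(K)$ is generated by Steinberg symbols, which are cycles $[g_1|g_2]-[g_2|g_1]$ with $g_1,g_2$ diagonal; see Milnor \cite[\S\S5, 8, 9]{milnor}. So $\omega|_Z$ is a linear combination of forms $d\log u\wedge d\log v$, with $u,v\in K^\times$. It is regular on $Z$, so it has at most logarithmic poles along the boundary of $Z\subset(\mathbb P^1)^{\dim Z}$. The only such forms are the invariant forms on $T'$.
\end{proof}

\section{The lowering operator}\label{sec-f}

We next construct the operator that relates the two filtrations.

\begin{para}[Hecke modifications]
Fix $t\in\ft$ with $\gamma(t)\notin\mathbb R$ for all $\gamma\in\Xi$, and let $\hbar\in[0,1]$. Then $\alpha(t)+j\hbar\neq0$ for all roots $\alpha$ and all $j\in\bZ$. Solving order by order, we see that an object with these parameters has a unique $\nabla$-invariant reduction to $T$ on the formal disc at $x$ which induces its flag.

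For $\lambda\in\Lambda$, twist this $T$-bundle by $\mathcal O(\lambda x)$, and glue it back to $E|_{C\setminus\{\bar x\}}$. By \eqref{eq-res}, this defines an isomorphism
\[
m_\lambda\colon Y_{\hbar,t}\longrightarrow Y_{\hbar,t-\hbar\lambda}\ .
\]
The construction works over the localization of $\bC[\hbar]$ at all $\gamma(t)+j\hbar$, so it spreads out to a Zariski neighbourhood of $[0,1]$. Hence $m_\lambda^*$ is a ring automorphism $\tau_\lambda$ of $H$ which is independent of $\hbar$.

At $\hbar=0$, the same construction gives an action of $\Lambda$ on the family $Y_{0,st}$, for $s\in\bC^\times$, preserving the Hitchin map. At $\hbar=1$, the map $m_\lambda$ changes neither the local system nor its flag. So the monodromy of $\mathrm R^\bullet\mu_*\bQ$ on $T^\circ$ factors through $\Lambda=\pi_1(T)$, and is given by the operators $\tau_\lambda^{\pm1}$.

Let $D_\lambda$ be the logarithm of the unipotent part of $\tau_\lambda$. These are commuting derivations of $H$, and they depend linearly on $\lambda$. Choose dual bases $\lambda_i,\lambda^i$ of $\Lambda\otimes\bQ$, and define operators on $H$ and on $\IH^\bullet(\MD)$ by
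\[
\Delta=\sum_iD_{\lambda_i}D_{\lambda^i}\ ,\qquad
f(v)=\frac1{|\Gamma|}\int_{C'}p\,\Delta\,\iota(v\otimes1)\ .
\]
Since $\iota$ and $p$ are defined over the whole line $\bA^1$, we may compute $f$ at $\hbar=0$ or at $\hbar=1$.
\end{para}

\begin{theorem}\label{thm-f}
We have $f(P_k)\subset P_{k-2}$ and $f(W_k)\subset W_{k-4}$ for all $k$, and $[[f,\delta],\delta]=4\delta$.
\end{theorem}

\begin{proof}
We start with $P$. By smoothness and properness, the complex $h_*\bQ_{Y_{0,0}}$ on $A'$ is the nearby cycle complex at $s=0$ of the direct images of the $Y_{0,st}$. So $\Lambda$ acts on it. The induced action on $H$ is $\tau_\lambda$, because the family is topologically trivial. The endomorphism algebra of this complex is finite-dimensional, so each $D_\lambda$ is also induced by an endomorphism of the complex.

Put $\mathcal K=h_*\cI_{\MD}$. Then $p\Delta\iota$ is induced by an endomorphism of $\mathcal K\boxtimes\bQ_{C'}$ on $A\times C'$. Pushing forward to $A$, and composing with the unit and trace maps of $C'$, we see that $f$ is induced by a morphism $\mathcal K\to\mathcal K[-2]$. Such a morphism lowers $P$ by $2$.

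Next, consider the admissible variation $\mathrm R^\bullet\mu_*\bQ$ on $T^\circ$. Its weight-graded pieces have abelian monodromy, and are semisimple by Deligne \cite[\S4.2]{deligne}. So $D_\lambda$ vanishes on $\Gr^W$. For $\lambda\neq0$, restrict the variation to the curve $s\mapsto e(t)\lambda(s)$, which lies in $T^\circ$ for small $s\neq0$. By admissibility, $D_\lambda$ has a monodromy filtration relative to $W$. This must be $W$ itself, so $D_\lambda W_k\subset W_{k-2}$. By \S\ref{para-weights}, $\Delta$ lowers the weights of $H$ by $4$, the shifts of $\iota$ and $p$ cancel, and $\int_{C'}$ preserves weights. This gives the bound for $W$.

Finally, we compute the commutator on $Y_{0,t}$. Let $\xi\in H\otimes\Lambda$ be the first Chern class of the $T$-bundle at $x$ given by the flag, and let $\kappa$ be the first Chern class of the tangent bundle of $C'$. For a weight $\eta$ of $V$, the map $m_\lambda$ twists the corresponding line bundle on the disc by $\mathcal O(jx)$, where $j=\eta(\lambda)$. This changes $\delta$ by $j\,\eta(\xi)+\frac12j(j+1)\kappa$. The weights of $V$ add up to zero, so
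\[
\tau_\lambda\delta=\delta+(\lambda,\xi)+\tfrac12(\lambda,\lambda)\kappa\ ,\qquad
\tau_\lambda\xi=\xi+\kappa\lambda\ ,\qquad\tau_\lambda\kappa=\kappa\ .
\]
Thus $D_\lambda(\delta)=(\lambda,\xi)$. Since the $D_\lambda$ are derivations, we obtain
\[
[[\Delta,\delta],\delta]=2(\xi,\xi)=4\theta\ ,\qquad\theta=\ch_2(E(V)_{\bar x})\ .
\]
The maps $\iota$, $p$, and $\int_{C'}$ commute with $\delta$, so the result follows from Lemma~\ref{lem-error}.
\end{proof}

\begin{lemma}\label{lem-error}
For $v\in\IH^\bullet(\MB)$, we have $\int_{C'}p\,\theta\,\iota(v\otimes1)=|\Gamma|\,\delta v$.
\end{lemma}

\begin{proof}
Work at $\hbar=1$ and over $\Sigma$, and write $\cI=\cI_{\MB}$. Cup product with $\theta$ acts on $q_*\bQ$, so we have an element
\[
p\,\theta\,\iota\in\Ext^4(\cI\boxtimes\bQ_\Sigma,\cI\boxtimes\bQ_\Sigma)=\bigoplus_j\Ext^{4-j}(\cI,\cI)\otimes\rH^j(\Sigma)\ .
\]
Let $u\in\Ext^2(\cI,\cI)$ be its integral over $C'$. We show that $\varepsilon=u-|\Gamma|\,\delta$ is zero.

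Firstly, $\varepsilon$ vanishes on the stable locus. Near this locus, $N$ is the coarse space of a Deligne--Mumford stack, so $\theta$ is pulled back from $N$. There, $p\theta\iota$ is multiplication by $\ch_2(E(V)_{\bar x})$, whose integral over $C'$ is $|\Gamma|\,\delta$ by \eqref{eq-delta}.

Secondly, $\varepsilon$ lies in $F^2$. When $\mu=1$, the $T$-local system given by the flag has trivial monodromy around $x$, and the $T$-bundle defining $\xi$ is its torsor of flat sections. This is algebraic in the local system, and locally constant in $x$. So the components of $\xi$ are rational multiples of Chern classes of algebraic line bundles on $X_{\Sigma,1}$, and $\theta=\frac12(\xi,\xi)$ lies in $F^2$. By \S\ref{para-weights}, we get $u\in F^2$.

Similarly, let $\mathcal M$ be the stack $\Hom_\varphi(\pi,G)/G^\circ$. The universal local system gives an algebraic vector bundle on $\mathcal M\times\Sigma$, so \eqref{eq-delta} shows that $\delta\in F^2\rH^2(\mathcal M)$, as in \cite{shende}. The first higher direct image of $\bQ$ under $\mathcal M\to\MB$ vanishes, since its stalks are the first cohomology groups of classifying spaces of reductive groups. So $\rH^2(\MB)\to\rH^2(\mathcal M)$ is injective, and $\delta\in F^2\rH^2(\MB)$ by strictness.

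Thirdly, the kernel of the restriction of $\Ext^2(\cI,\cI)$ to the stable locus is pure of weight $2$. By Goldman and Millson \cite{gm} and Simpson \cite[II, \S10]{simpson}, the completion of $\MB$ at any point is that of the quotient of a quadratic cone by the stabilizer. This depends only on the formality of the differential graded Lie algebra of the adjoint local system, so it holds for disconnected $G$. By Artin approximation, $\MB$ is \'etale locally a cone with a contracting $\Gm$-action. Hence the stalks of $\cI$ are pure of weight $j$ in degree $j$. By duality, the same holds for the stalks of $i^!\cI$, where $i\colon S\to\MB$ is a stratum of a stratification adapted to $\cI$ and to the stable locus.

If $S$ has codimension $c>0$, then $i^*\cI$ lies in degrees at most $c-1$, and $i^!\cI$ in degrees at least $c+1$. Therefore,
\[
\Ext^2(i^*\cI,i^!\cI)=\Hom(\mathcal H^{c-1}i^*\cI,\mathcal H^{c+1}i^!\cI)
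\]
is pure of weight $2$. Removing the non-stable strata one at a time, we see that the kernel in question is an iterated extension of subquotients of these groups.

A rational class in $F^2$ of a pure Hodge structure of weight $2$ is zero, so $\varepsilon=0$.
\end{proof}

\section{Comparison of the filtrations}

We now combine Theorems~\ref{thm-chl} and~\ref{thm-f}, and drop the assumption on the centre.

\begin{theorem}\label{thm-main}
Let $C$ be a connected smooth projective complex curve of genus at least $2$, let $G$ be a complex reductive group, not necessarily connected, and let $\varphi\colon\pi_1(C)\to G/G^\circ$ be any homomorphism. Then, under the non-abelian Hodge correspondence,
\[
P_k\,\IH^\bullet(\MD)=W_{2k}\,\IH^\bullet(\MB)=W_{2k+1}\,\IH^\bullet(\MB)
\]
for all $k$. The same holds for the full character variety $\Hom(\pi_1(C),G)\git G$ and the corresponding moduli space of $G$-Higgs bundles.
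\end{theorem}

\begin{proof}
As in \S\ref{para-bundles}, we may assume that $\varphi$ is surjective.

Suppose first that $\mathrm Z(G)$ is finite. Let $J_k$ denote either $P_{k+n/2}$ or $W_{2k+n}$. In both cases, $\delta J_k\subset J_{k+2}$, and $\delta^k\colon\Gr^J_{-k}\to\Gr^J_k$ is an isomorphism. For $P$, this is relative hard Lefschetz and \S\ref{para-delta}; for $W$, it is Theorem~\ref{thm-chl}. So there is an $\mathfrak{sl}_2$-triple $(\delta,h_0,f_0)$ on $\Gr^J$, where $h_0$ acts by $k$ on $\Gr^J_k$.

By Theorem~\ref{thm-f}, $f$ induces an operator $\bar f$ of degree $-2$ on $\Gr^J$, and $(\ad\delta)^2(\bar f+2f_0)=0$. In a finite-dimensional representation of $\mathfrak{sl}_2$, the square of the raising operator is injective in weight $-2$. Hence $\bar f=-2f_0$. It follows that $\frac12[f,\delta]$ preserves $J$ and acts by $k$ on $\Gr^J_k$, so
\[
J_k=\bigoplus_{j\leq k}\ker\bigl(\tfrac12[f,\delta]-j\bigr)\ .
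\]
The right-hand side is the same for both choices of $J$. There are no odd weights by Theorem~\ref{thm-chl}, so this case is proved.

In general, put $S=\mathrm Z(G)^\circ$. Choose a homomorphism from $G$ to a torus which restricts to an isogeny on $S$, and let $G_1$ be its kernel. Then $G=G_1S$, and $\Phi=G_1\cap S$ is finite. As $\rH_1(C,\bZ)$ is free, homomorphisms from $\pi$ lift along isogenies of tori. So multiplication identifies $\MB$ with the quotient of
\[
\coprod_\psi\MB(G_1,\psi)\times\MB(S)
\]
by the finite group $\rH^1(C,\Phi)$, where $\psi\colon\pi\to G_1/G_1^\circ$ runs through the lifts of $\varphi$. The corresponding map of Higgs moduli spaces is proper, and it is topologically the same quotient by the functoriality of \eqref{eq-nah}.

The preimage of $\psi(\pi)$ in $G_1$ generates $G$ together with $S$, so it has finite centre, and the theorem holds for $(G_1,\psi)$. It also holds for $S$. Indeed, $\MD(S)$ is the product of an abelian variety with the Hitchin base, and $\MB(S)$ is a torus, so $\rH^j$ has perversity $j$ and weight $2j$. Both filtrations are compatible with products, and with taking invariants of finite groups acting algebraically. This proves the first statement. The second follows by taking invariants again, as in \S\ref{para-nah}.
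\end{proof}

\begin{remark}
By Example~\ref{eg}, the theorem also applies to all central twists, and to the fixed loci of finite groups of automorphisms of a connected structure group. Taking the trivial action gives $P=W$ for the moduli spaces of the twisted sectors of the Higgs stack.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{alper} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013), 2349--2402.

\bibitem{bbg} G. Barajas, S. Basu, and O. Garc\'ia-Prada, \emph{Finite group actions on Higgs bundle moduli spaces}, arXiv:2011.04017.

\bibitem{bggm} G. Barajas, O. Garc\'ia-Prada, P. B. Gothen, and I. Mundet i Riera, \emph{Non-connected Lie groups, twisted equivariant bundles and coverings}, arXiv:2208.09022.

\bibitem{bbd} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{by} P. Boalch and D. Yamakawa, \emph{Twisted wild character varieties}, arXiv:1512.08091.

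\bibitem{bu} C. Bu, \emph{Proper moduli spaces of orthosymplectic complexes}, arXiv:2512.24275.

\bibitem{dchm} M. A. de Cataldo, T. Hausel, and L. Migliorini, \emph{Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. 175 (2012), 1329--1407.

\bibitem{dcm} M. A. de Cataldo and D. Maulik, \emph{The perverse filtration for the Hitchin fibration is locally constant}, Pure Appl. Math. Q. 16 (2020).

\bibitem{deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{deodhar} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985), 499--511.

\bibitem{faltings} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993), 507--568.

\bibitem{fm} C. Felisetti and M. Mauri, \emph{$P=W$ conjectures for character varieties with symplectic resolution}, J. \'Ec. polytech. Math. 9 (2022).

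\bibitem{fhz} A. Fernandez Herrero and S. Zhang, \emph{Meromorphic Hodge moduli spaces for reductive groups in arbitrary characteristic}, arXiv:2307.16755.

\bibitem{fg} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006), 1--211.

\bibitem{fu} Fu, \emph{The $PI=WI$ conjecture for connected complex reductive groups}, preprint, cited in \cite{hs}.

\bibitem{gm} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988), 43--96.

\bibitem{ghjw} K. Guruprasad, J. Huebschmann, L. Jeffrey, and A. Weinstein, \emph{Group systems, groupoids, and moduli spaces of parabolic bundles}, Duke Math. J. 89 (1997), 377--412.

\bibitem{hmms} T. Hausel, A. Mellit, A. Minets, and O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.

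\bibitem{hrv} T. Hausel and F. Rodriguez-Villegas, \emph{Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque 370 (2015), 113--156.

\bibitem{hs} P. Huang and T. Su, \emph{The geometric $P=W$ conjecture for rank two character varieties}, arXiv:2612.03158.

\bibitem{jeffrey} L. Jeffrey, \emph{Group cohomology construction of the cohomology of moduli spaces of flat connections on 2-manifolds}, Duke Math. J. 77 (1995), 407--429.

\bibitem{ms} D. Maulik and J. Shen, \emph{The $P=W$ conjecture for $\GL_n$}, Ann. of Math. 200 (2024), 529--556.

\bibitem{mellit} A. Mellit, \emph{Toric stratifications of character varieties}, Publ. Math. IH\'ES (2025).

\bibitem{milnor} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton University Press, 1971.

\bibitem{oai} OpenAI, \emph{$P=W$ in composite rank for fixed determinant}, preprint (24 September 2026), \texttt{github.com/openai/math}.

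\bibitem{saito} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.

\bibitem{shende} V. Shende, \emph{The weights of the tautological classes of character varieties}, Int. Math. Res. Not. (2017).

\bibitem{shu} C. Shu, \emph{E-polynomials of generic $\GL_n\rtimes\langle\sigma\rangle$-character varieties: branched case}, Forum Math. Sigma 11 (2023).

\bibitem{simpson} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79 (1994), 47--129, and 80 (1994), 5--79.

\bibitem{simpson-hodge} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997), 217--281.

\bibitem{su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\end{thebibliography}

\end{document}
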